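\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Op}{O_{\prec}}

\begin{document}

\title{Cube root fluctuations for ASEP$(q,j)$, and the steady states of braided ASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
ASEP$(q,j)$ and braided ASEP come from Hecke algebras and satisfy Markov dualities. When a site can hold more than one particle, no formula is known for their translation invariant stationary measures. We prove three results at fixed $q\in(0,1)$.

(1) Both processes, and more generally all periodic finite range random walks on the Hecke algebra, have a strictly concave flux and a unique ergodic stationary measure of each density.

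(2) In stationary ASEP$(q,j)$, the current has sub--Gaussian fluctuations on the scale $\sqrt t$. Away from half filling, the particle number in an interval of length $n$ fluctuates by at most $n^{1/2+o(1)}$.

(3) ASEP$(q,j)$ obeys the Kardar--Parisi--Zhang upper bounds at almost every density: the current across a characteristic fluctuates by at most $t^{1/3+o(1)}$, and a second class particle by at most $t^{2/3+o(1)}$. For i.i.d.\ initial data, the exponent $1/3$ is attained at each such density where the flux has nonzero curvature.

The main tool is an identity which expresses a covariance of currents as a sum over branch points of second class particles.
\end{abstract}

\section{Statement of Results}

\subsection{Description of models}
Fix $q\in(0,1)$ and an integer $m=2j\geq1$. Our $q$ is the $q^2$ of \cite{CGRS,Kuan}, and particles drift to the right.

\subsubsection{ASEP$(q,j)$}
Each site of $\Z$ holds at most $m$ particles. If two neighboring sites hold $(k,k')$ particles, then
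\begin{equation}\label{rates}
\begin{aligned}
(k,k')&\to(k-1,k'+1)&&\text{at rate }(1-q^k)(1-q^{m-k'}),\\
(k,k')&\to(k+1,k'-1)&&\text{at rate }q^{m+1+k-k'}(1-q^{m-k})(1-q^{k'}).
\end{aligned}
\end{equation}
Up to a constant time change, this is the process of Carinci, Giardin\`a, Redig and Sasamoto \cite{CGRS}. They showed that for $m\geq2$ it has no nontrivial translation invariant stationary measure of product form.

\subsubsection{Braided ASEP}
This process was introduced by Kuan \cite{Kuan}. It has the same state space. After reflecting space, its jumps are
$$
(k,k')\to(l,k+k'-l)\quad\text{at rate }\binom{k'}{l}_q\,(q^{m-k};q^{-1})_{k'-l}\;q^{(m-k-k'+l)l}.
$$

\subsubsection{Hecke walks}
Let $\eta\in\{0,1\}^{\Z}$. The \emph{letter} $T_i$ acts on the sites $i,i+1$. With probability $q$ it swaps their contents. Otherwise it sorts them, putting the larger on the right.

Fix finitely many words $w=(i_1,\ldots,i_\ell)$ with rates $r_w>0$, such that every residue modulo $m$ occurs in some word. In the corresponding \emph{Hecke walk}, for each $w$ and each $z\in\Z$, a clock of rate $r_w$ rings and applies $T_{i_1+mz},\ldots,T_{i_\ell+mz}$ in this order. See \cite{Buf} for this point of view.

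Group the sites into \emph{blocks} $\{mx+1,\ldots,mx+m\}$. Both models above record the number of particles in each block of a Hecke walk (Section \ref{hecke}). We state all results on the fine lattice, so densities lie in $[0,1]$.

\subsection{Height functions}
The height function satisfies $h(x-1,t)-h(x,t)=\eta_t(x)$. It increases by one when a particle crosses from $x$ to $x+1$, and decreases by one at the opposite crossing. Real positions are rounded down. A law is \emph{homogeneous} if it is invariant under shifts by $m$. It \emph{has density} $\rho$ if the empirical density is almost surely $\rho$.

Let $n$ be a large parameter, by default the time horizon. We write $X\prec Y$, or $X=\Op(Y)$, if for all $\delta,p>0$ and all large $n$,
$$
\PP(|X|>n^\delta Y)\leq n^{-p},
$$
uniformly in the other parameters. An event has \emph{overwhelming probability} if it fails with probability $O(n^{-p})$ for every $p$.

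\subsection{Main Theorems}

\subsubsection{Stationary measures}
\begin{theorem}\label{steady}
For every Hecke walk there is a strictly concave function $f$ on $[0,1]$, with $f(0)=f(1)=0$, such that the following hold. Put $g(v)=\max_\rho\,(f(\rho)-\rho v)$.

(a) Uniformly in the initial condition,
$$
h(x,t)=\min_y\Big[h(y,0)+t\,g\Big(\frac{x-y}t\Big)\Big]+\Op(\sqrt t).
$$

(b) For each $\rho\in[0,1]$ there is a unique homogeneous stationary measure $\nu_\rho$ of density $\rho$. It is ergodic under shifts by $m$, its mean current is $f(\rho)$, and the process converges to it from every homogeneous law of density $\rho$.
\end{theorem}

The general theory of attractive systems \cite{BGRS}, which followed the work \cite{Sep} on $K$--exclusion, gives a hydrodynamic limit. It gives stationary measures only for an unspecified closed set of densities. Strict concavity of $f$ is the same as differentiability of $g$. The analogous statement for planar percolation was proved recently in \cite{OAI,JRS}. Those results do not cover processes with backward jumps, and we do not use them.

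\subsubsection{Normal fluctuations}
\begin{theorem}\label{normal}
Start ASEP$(q,j)$ from $\nu_\rho$, where $0<\rho<1$.

(a) There is $C=C(q,j)$ such that for all $t\geq0$ and $|\lambda|\leq1$,
$$
\E\exp\Big(\lambda\big[h(0,t)-h(0,0)-tf(\rho)\big]\Big)\leq e^{C\lambda^2t}.
$$

(b) If $\rho\neq1/2$, then $h(0,0)-h(n,0)=\rho n+\Op(\sqrt n)$. This is uniform for $\rho$ in compact subsets of $(0,1)\setminus\{1/2\}$.
\end{theorem}

\subsubsection{KPZ exponents}
Being concave, $f$ has a second order Taylor expansion at almost every point.

\begin{theorem}\label{kpz}
Consider ASEP$(q,j)$. Let $\rho\in(0,1)\setminus\{1/2\}$ be a point where $f$ has a second order Taylor expansion, and let $v=f'(\rho)$. Suppose that the initial condition is independent of the clocks and satisfies
$$
h(y,0)-h(0,0)+\rho y\prec\sqrt{|y|}\qquad\text{for }1\leq|y|\leq t^2.
$$
This holds for $\nu_\rho$, for flat data, and for i.i.d.\ block occupation numbers of mean $m\rho$. Then:

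(a) $h(vt,t)-h(0,0)=t\,g(v)+\Op(t^{1/3})$.

(b) A second class particle started at the origin is at $vt+\Op(t^{2/3})$ at time $t$.

(c) If $f''(\rho)\neq0$ and the initial block occupation numbers are i.i.d.\ and not constant, then
$$
\mathrm{Var}\big(h(vt,t)-h(0,0)\big)=t^{2/3+o(1)}.
$$
\end{theorem}

\begin{example}
For $m=1$, the measure $\nu_\rho$ is Bernoulli and $f(\rho)=(1-q)^3\rho(1-\rho)$. Theorem \ref{kpz} is then a weak form of the theorem of Bal\'azs and Sepp\"al\"ainen \cite{BS}. Much more is known in this case \cite{TW,ACH}.
\end{example}

The method of \cite{BS} and its extension \cite{BKS} need product stationary measures, and \cite{TW,ACH} need exact solvability. For $m\geq2$, duality gives an exponential moment of the current \cite{CGRS}, and convergence to the KPZ equation as $q\to1$ \cite{CST}. To our knowledge, no bound with an exponent below $1/2$ was known at fixed $q$.

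\begin{remark}
We do not prove Tracy--Widom limits. We also do not prove that $f''\neq0$, so the lower bound in (c) depends on that hypothesis; parts (a) and (b) are unconditional for almost every $\rho$. Half filling is excluded because the characteristic speed may vanish there. For braided ASEP we prove only Theorem \ref{steady}, since its second class particles can cross each other.
\end{remark}

\section{Background}

\subsection{Hecke algebra and fusion}\label{hecke}
The letters act in the same way on colorings by any totally ordered set. They satisfy the braid relations and $T_i^2=(1-q)T_i+q$. Each is reversible for the weights $q^{\mathrm{inv}}$, where $\mathrm{inv}$ counts the pairs of sites with the larger color on the left.

The \emph{symmetrizer} of an interval is the convex combination proportional to $\sum_wq^{-\ell(w)}T_w$, summed over the permutations of the interval. It rearranges the colors there at random, with weights $q^{\mathrm{inv}}$. After a block with $k$ particles is symmetrized, its last site is occupied with probability $(1-q^k)/(1-q^m)$. Its first site is empty with probability $(1-q^{m-k})/(1-q^m)$.

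For each pair of adjacent blocks, at rate $(1+q)(1-q^m)^2$, do the following: symmetrize both blocks, then the two sites where they meet, then both blocks again. This Hecke walk gives \eqref{rates}. It is invariant under $\eta(i)\mapsto1-\eta(1-i)$, so $f(\rho)=f(1-\rho)$ for ASEP$(q,j)$.

Braided ASEP comes from the reduced word that exchanges two adjacent blocks \cite{Kuan}. This word gives the fused braid of \cite{CP}.

\subsection{The basic coupling}
The rings and the swap/sort choices form the \emph{noise}. We run all initial conditions with the same noise. Then the order $\eta^1\leq\eta^2$ is preserved, and the sites where $\eta^1<\eta^2$ are the \emph{second class particles}.

We use the following standard facts without comment. Information travels at bounded speed, up to exponential tails. Heights change by $\Op(1)$ in unit time. Bounds of the form $\prec$ hold simultaneously for polynomially many variables. For our variables they also imply the corresponding moment bounds.

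The next lemma is the comparison with blocking measures used in \cite{BS,BKS}.

\begin{lemma}\label{labels}
Let $\eta^1\leq\eta\leq\eta^2$, where $\eta^1$ and $\eta^2$ differ at finitely many sites. Read $\eta$ along the second class particles, from left to right. If this word is initially $0\cdots01\cdots1$, then at any time $\PP(\mathrm{inv}\geq k)\leq Cq^{k/2}$.
\end{lemma}
\begin{proof}
Condition on the evolution of $(\eta^1,\eta^2)$. The word then evolves by a fixed sequence of letters, one for each letter that acts on two second class particles. The swap/sort choices of these letters are still independent. Each letter preserves the weights $q^{\mathrm{inv}}$, so every word has probability at most $q^{\mathrm{inv}}$ at all times. The number of words with $k$ inversions is at most the number of partitions of $k$, which is $e^{O(\sqrt k)}$.
\end{proof}

Let $H(y,s;x,t)$ be the height at $(x,t)$ of the process started at time $s$ from the step $x\mapsto(y-x)^+$. It is $1$--Lipschitz in $x$ and in $y$. Since steps are ordered,
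\begin{equation}\label{monge}
H(y,s;x,t)-H(y,s;x',t)\ \text{ is nondecreasing in }y\text{ when }x<x'.
\end{equation}

\subsection{Markov duality}
We use the one particle case of the duality of \cite{Sch,CGRS,Kuan} to show that the current is positive.

\begin{lemma}\label{positive}
There is $c>0$ such that $\E H(0,0;0,t)\geq ct-C$.
\end{lemma}
\begin{proof}
Start from the step at $0$, and let $\psi_t(x)=q^{x/2}\,\E[\eta_t(x)q^{h(x,t)}]$. Then $\psi_0\in\ell^2(\Z)$. Checking the four states of two sites shows that $T_x$ acts on $(\psi(x),\psi(x+1))$ by the matrix
$$
\begin{pmatrix}0&\sqrt q\\ \sqrt q&1-q\end{pmatrix}.
$$
Put $e_x=\psi(x)-\sqrt q\,\psi(x+1)$. Then $\|\psi\|^2-\|T_x\psi\|^2=(1-q)e_x^2$, and $\|\psi-T_x\psi\|\leq C|e_x|$. It follows that a word $w$ decreases $\|\psi\|^2$ by at least $c\sum_{x\in w}e_x^2$.

Now $2\langle\psi,T_w\psi-\psi\rangle\leq\|T_w\psi\|^2-\|\psi\|^2$ and $\sum_xe_x^2\geq(1-\sqrt q)^2\|\psi\|^2$. Hence $\|\psi_t\|\leq Ce^{-ct}$, and
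$$
\E\,q^{h(0,t)}=(1-q)\sum_{x\leq0}q^{-x/2}\psi_t(x)\leq Ce^{-ct}.
$$
Jensen's inequality finishes the proof.
\end{proof}

\section{Proofs}
Section \ref{var} shows that a Hecke walk is a directed metric up to small errors. For Theorem \ref{steady}, a linear piece of $f$ would confine geodesics to a tube as narrow as the fluctuations, and we show that this is impossible. Theorem \ref{normal} is the main step. Its proof moves an inserted ring through time, and finds that only branch points of second class particles contribute. Theorem \ref{kpz} then follows by iterating the relations $\text{height}^2\lesssim\text{width}$ and $\text{width}^2\lesssim\text{time}\times\text{height}$. These are the two halves of the KPZ scaling relations; compare \cite{Cha}.

\subsection{A variational formula}\label{var}
The first lemma is an approximate form of the envelope property in \cite{Sep}. Related approximations for ASEP appear in \cite{ACH}.

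\begin{lemma}\label{HL}
For every solution $h$ and all $0\leq t-s\leq n$,
$$
0\leq\min_y\big[h(y,s)+H(y,s;x,t)\big]-h(x,t)\prec1 .
$$
The minimum may be restricted to $|y-x|\leq Cn$. In particular, $H$ satisfies the triangle inequality exactly.
\end{lemma}
\begin{proof}
At time $s$, fill all sites up to $y$. Let $h'$ be the resulting solution, normalized to agree with $h$ on $[y,\infty)$. The difference $h'-h$ is nonincreasing in $x$ and vanishes at $+\infty$. The difference $h'-h(y,s)-H(y,s;\cdot,\cdot)$ is nonincreasing and vanishes at $-\infty$. The dynamics preserves both properties, which gives the first inequality.

Next, let $h^1,h^2$ be solutions whose configurations are ordered and differ at finitely many sites. Let $\tilde h$ start from $\min(h^1,h^2)$. We claim that at time $t$,
\begin{equation}\label{two}
0\leq\min(h^1,h^2)-\tilde h\prec1 .
\end{equation}
This is trivial unless the monotone function $h^2-h^1$ changes sign. If it does, the word of Lemma \ref{labels} is initially $0^a1^b$ for some $a,b$. Suppose that $i$ second class particles lie weakly to the left of $x$ at time $t$. The difference in \eqref{two} is then the number of ones among the first $i$ letters, minus $(i-a)^+$. This lies in $[0,\mathrm{inv}]$, which proves the claim.

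By finite speed of propagation, we may make the configuration at time $s$ full to the left of $x-Cn$ and empty to the right of $x+Cn$. Its height is then the minimum of the steps $h(y,s)+(y-\cdot)^+$ over $|y-x|\leq Cn$. Arrange these steps, in order, as the leaves of a binary tree. The minima over two sibling subtrees have ordered configurations. Apply \eqref{two} at each vertex. The tree has depth $O(\log n)$, so the total error is $\Op(1)$.
\end{proof}

\begin{lemma}\label{shape}
There is a convex function $g\geq\max(-v,0)$, with equality for large $|v|$, such that for $1\leq t-s\leq n$,
$$
H(y,s;x,t)=(t-s)\,g\Big(\frac{x-y}{t-s}\Big)+\Op(\sqrt{t-s}).
$$
\end{lemma}
\begin{proof}
We follow the idea of \cite{Ale}. Let $\phi_t(x)=\E H(0,0;x,t)$ for $x\in m\Z$, interpolated linearly. It is convex by \eqref{monge} and periodicity. Also $\E H(y,s;x,t)=\phi_{t-s}(x-y)+O(1)$.

Resampling the noise in one unit of time changes the heights at the end of that unit by $\Op(1)$. By Lemma \ref{HL}, it changes $H$ by $\Op(1)$. Burkholder's inequality now gives $H-\E H\prec\sqrt{t-s}$.

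For $t^2\leq T\leq t^4$, cut $[0,T]$ into pieces of length $t$ and a remainder, and apply Lemma \ref{HL} at each cut. Replace each piece by its mean. By convexity, equal displacements are optimal. So for every $\delta>0$, uniformly in $v$,
$$
\phi_T(Tv)/T=\phi_t(tv)/t+O(t^{-1/2+\delta}).
$$
Iterating along $t,t^2,t^4,\ldots$ shows that $\phi_t(tv)/t$ converges at this rate to a convex function $g$. The remaining properties follow from $H\geq(y-x)^+$ and finite speed of propagation.
\end{proof}

Put $f(\rho)=\min_v(g(v)+\rho v)$. This function is concave and vanishes at $0$ and $1$. The two lemmas prove Theorem \ref{steady}(a). By Lemma \ref{positive}, $\max f=g(0)>0$, so $f>0$ on $(0,1)$.

\subsection{Proof of Theorem \ref{steady}}
Suppose, for a contradiction, that $f$ is affine with slope $v$ on a maximal interval $[\rho-\beta,\rho+\beta]$, where $\beta>0$. Define
$$
D(y,s;x,t)=H(y+vs,s;x+vt,t)+\rho(x-y)-(t-s)g(v).
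$$
It satisfies the triangle inequality. Up to additive constants, it is $1$--Lipschitz in $x$ and $y$, and its law is translation invariant. Its shape function is
\begin{equation}\label{corner}
\mu(u)=g(v+u)-g(v)+\rho u=\beta|u|+o(u)\qquad(u\to0).
\end{equation}
Let $d(t)=1+\|D(0,0;0,t)^+\|_{L^8}$. By Lemma \ref{shape}, $d(t)=O(t^{0.6})$.

Call $(t,W)$ \emph{admissible} if $t$ is a power of two and $d(s)\leq(s/t)^{1/4}W$ for all powers of two $s\leq t$. Then $W\geq t^{1/4}$, so errors $\Op(1)$ are negligible compared with $W$.

\begin{lemma}\label{apriori}
Let $(t,W)$ be admissible, and let $s,s'$ range over the integers in $[0,t]$.

(a) $\E\max_{s\leq s'}D(0,s;0,s')^+\leq CW$.

(b) $\PP\big(D(0,0;z,s)\leq\beta|z|-\lambda W\text{ for some }z,s\big)\leq C/\lambda$. The same bound holds for $D(z,s;0,t)$.
\end{lemma}
\begin{proof}
(a) The expected maximum of $D^+$ over the dyadic intervals of length $s$ is at most $C(t/s)^{1/8}d(s)\leq C(s/t)^{1/8}W$. Every interval is a union of dyadic ones, with at most two of each length. Sum over the lengths.

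(b) Fix a sign, and let $A_s=\inf_z[D(0,0;z,s)\pm\beta z]$. Up to $O(1)$, this equals $\min_x[H(0,0;x,s)+rx]-sf(r)$ with $r=\rho\pm\beta$. By the triangle inequality and independence in time, $\E A_s+C$ is subadditive. By Lemma \ref{shape} it is $o(s)$. Hence $\E A_t\geq-C$. Since $A_t\leq D(0,0;0,t)$, we get $\E A_t^-\leq CW$.

Let $s$ be the first time with $A_s\leq-\lambda W$, and let $z$ nearly attain the infimum. Then $A_t\leq-\lambda W+1+D(z,s;z,t)$. For large $\lambda$, part (a) shows that the last term is at most $\lambda W/2$ with conditional probability at least $1/2$. So such an $s\leq t$ exists with probability at most $2\PP(A_t\leq-\lambda W/3)\leq C/\lambda$. The same argument applies with time reversed.
\end{proof}

We say that two noises \emph{agree in the tube of radius $R$} if they share all rings whose words touch the set $|x-vs|\leq R+1$, and are independent elsewhere. Outside the tube we allow the rates to be lowered.

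\begin{lemma}\label{tube}
Let $h,h'$ be driven by two such noises, with $R,t\leq n$. On the event that $h\leq h'$ at time $0$ and at the points $(vs\pm R,s)$ for $s=1,\ldots,t$, we have $h(x,t)\leq h'(x,t)+\Op(1)$ for $|x-vt|\leq R$.
\end{lemma}
\begin{proof}
Let $u=h-h'$. A \emph{discrepancy} is a site $i$ with $u(i-1)\neq u(i)$, and its \emph{level} is the larger of these two values. A shared letter creates no discrepancies. It changes a level only when it swaps two opposite discrepancies, and then the change is $1$. Had the letter sorted instead, both would have disappeared.

So during one stay in the tube, the level of a discrepancy changes $k$ times with probability at most $q^k$. There are polynomially many stays, and each begins at a level at most $\Op(1)$. Finally, $u(x,t)$ is bounded by a boundary value or by the level of a discrepancy in the tube.
\end{proof}

For admissible $(t,W)$ and $R=MW$, let $\mathcal E$ be the event that for both signs and all $s=1,\ldots,t$,
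$$
D(\pm R,0;\pm R,s),\ D(0,0;0,t)\leq\tfrac14\beta R,\qquad
D(0,0;\pm R,s),\ D(\pm R,0;0,t)\geq\tfrac34\beta R .
$$
By Lemma \ref{apriori}, $\PP(\mathcal E)\geq1-C/M$.

\begin{lemma}\label{local}
Let two noises agree in the tube of radius $R$. On the event that both satisfy $\mathcal E$, we have $D(0,0;x,t)-D'(0,0;x,t)\prec1$ for $|x|\leq\beta R/8$.
\end{lemma}
\begin{proof}
Run the first noise from the minimum of the three steps $(y-\cdot)^+-\lfloor\rho y\rfloor$, where $y\in\{0,\pm R\}$. By \eqref{two}, in the coordinates of $D$ this solution is $\min_yD(y,0;\cdot,\cdot)+\Op(1)$. On the sides of the tube it lies below the solution $D'(0,0;\cdot,\cdot)$. At $(x,t)$ the minimum is attained at $y=0$. Apply Lemma \ref{tube}, and then exchange the two noises.
\end{proof}

\begin{prop}\label{quarter}
$d(t)=O(t^{1/4})$ along powers of two.
\end{prop}
\begin{proof}
Suppose not. Take a record time of $d(s)/s^{1/4}$, and let $\tau$ maximize $d(s)/s^{2/3}$ over the powers of two from that time on. This gives arbitrarily large $\tau$ with
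$$
d(s)\leq(s/\tau)^{1/4}d(\tau)\quad(s\leq\tau),\qquad d(s)\leq(s/\tau)^{2/3}d(\tau)\quad(s\geq\tau).
$$
Put $t=\tau/2$ and $W=d(\tau)$. Then $(kt,k^{2/3}W)$ is admissible for every power of two $k$. All limits below are taken along this sequence, with the other parameters fixed.

\emph{Step 1: for all $K,\delta>0$, uniformly in $|x|\leq KW$,}
$$
\PP\big(D(0,0;x,t)\leq\beta|x|-\delta W\big)\to0 .
$$
Otherwise the probability is at least some $\pi>0$ along a subsequence, say with $x\geq0$. Concatenate $k$ such pieces. With probability at least $\pi^k$,
$$
D(0,0;kx,kt)\leq\beta kx-k\delta W+Ck.
$$
Consider the translates of this event to $y_i=3iMk^{2/3}W$, for $1\leq i\leq I=\lceil10\pi^{-k}\rceil$. For each $i$, resample the noise outside the $i$th tube, independently for different $i$. The $I$ resulting noises are independent. Take $M$ large depending on $I$ and $K$, and apply Lemma \ref{local}. With probability at least $2/3$, some $i$ satisfies
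$$
D(y_i,0;y_i+kx,kt)\leq\beta kx-k\delta W/2.
$$
Let $\theta=\lceil W^{3/2}\rceil\leq t$. By Lemma \ref{shape} and \eqref{corner}, $D(0,-\theta;y_i,0)=\beta y_i+o(W)$ in probability. So with probability at least $1/2$, some $z$ satisfies $D(0,-\theta;z,kt)\leq\beta|z|-k\delta W/3$. For large $k$, this contradicts Lemma \ref{apriori}(b) for the pair $(2kt,(2k)^{2/3}W)$.

\emph{Step 2: $D(0,0;0,t)^+/W\to0$ in probability.}
Fix $\kappa>0$ and a large power of two $k$. By Lemmas \ref{HL} and \ref{apriori}, the following holds with probability at least $2/3$. There are points $z_0=0,z_1,\ldots,z_k=0$ such that $D_i=D(z_{i-1},(i-1)t;z_i,it)$ satisfy
$$
\sum_iD_i\leq Ck^{2/3}W,\qquad\max_i|z_i|\leq Ck^{2/3}W.
$$
Apply Step 1 on a fine grid and use the Lipschitz property. With probability tending to one, $D_i+W/k\geq\beta|z_i-z_{i-1}|$ for all $i$.

These nonnegative numbers $D_i+W/k$ have sum at most $Ck^{2/3}W$. So some run of $\ell=\lfloor c\kappa k^{1/3}\rfloor$ consecutive ones has sum at most $\kappa W$. During this run, $z_i$ moves by at most $\kappa W/\beta$. Hence some $y\in\kappa W\Z$ satisfies $D(y,(i-1)t;y,it)\leq C_1\kappa W$ throughout the run, where $C_1$ depends only on $\beta$.

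There are at most $Ck^2/\kappa$ choices of $y$ and of the run. Suppose that $\PP(D(0,0;0,t)>2C_1\kappa W)\geq\pi>0$ along a subsequence. Independence in time then gives $1/2\leq Ck^2\kappa^{-1}(1-\pi)^\ell$, which is false for large $k$.

\emph{Step 3.}
We have $D(0,0;0,2t)^+\leq X+X'+C$, where $X,X'$ are independent copies of $D(0,0;0,t)^+$. Also $\|X\|_8\leq2^{-1/4}W$. By Step 2, the moments of $X/W$ of order at most $7$ tend to zero. Therefore
$$
(1-o(1))W^8\leq2\,\E X^8\leq W^8/2,
$$
a contradiction.
\end{proof}

We finish the proof of strict concavity by a change of measure, in the spirit of \cite{WA}. By Proposition \ref{quarter}, there is $K$ such that $(t,W)$ with $W=Kt^{1/4}$ is admissible for every power of two $t$. Fix a large $\lambda$, then $M\gg\lambda$, and put $\epsilon=\lambda W/t$.

Let $D''$ be driven by a noise with all rates multiplied by $1-\epsilon$. Changing time and using $f(\rho)=g(v)+\rho v$ gives, jointly in law,
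\begin{equation}\label{slow}
D''(y,0;x,s)=D\big(y,0;x+v\epsilon s,(1-\epsilon)s\big)-\epsilon sf(\rho).
\end{equation}
The shifts here are $O(\lambda W)$, so this noise also satisfies $\mathcal E$ with probability at least $1-C/M$.

Let $D'$ use the original noise in the tube of radius $MW$, and an independent slowed noise outside. The relative entropy between the noises of $D'$ and $D''$ on $[0,t]$ is $O(\epsilon^2tMW)=O(t^{-1/4})$. Take $x=-v\epsilon t$. By \eqref{slow} and Lemmas \ref{apriori}(a) and \ref{local}, with probability at least $2/3$,
$$
D(0,0;x,t)\leq\big(C-\lambda f(\rho)\big)W.
$$
Here $C$ does not depend on $\lambda$, and $f(\rho)>0$. For large $\lambda$ this contradicts Lemma \ref{apriori}(b). Hence $f$ is strictly concave.

Part (b) now follows by the coupling method of \cite{Lig}. Start from a homogeneous law with empirical density $\varrho$, possibly random. By part (a), $(h(0,t)-h(0,0))/t\to f(\varrho)$ in $L^1$. Now start from a law of density $\rho$, and let $\nu$ be a Ces\`aro limit. Then $\nu$ is stationary, with mean density $\rho$ and mean current $f(\rho)$. So $\E_\nu\varrho=\rho$ and $\E_\nu f(\varrho)=f(\rho)$. By strict concavity, $\nu$ has density $\rho$.

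Next, couple two homogeneous laws of density $\rho$. The density of discrepancies is nonincreasing in time. A Ces\`aro limit of the coupled process is stationary, so no annihilations occur in it. Every finite interval lies in a finite interval that can be sorted with positive probability in unit time, and sorting annihilates opposite discrepancies. So the two configurations are ordered under this limit. Both have density $\rho$, so they are equal.

Thus the density of discrepancies tends to zero, which proves uniqueness and convergence. Finally, the process started from a Bernoulli measure is ergodic at each time. Ergodicity passes to limits in which the density of discrepancies vanishes. \qed

\subsection{Proof of Theorem \ref{normal}}
In the proof of part (a) we use a different coupling. To apply a symmetrizer, order the sites of its interval at random, according to the positions it would give to distinct colors, largest first. Then fill the sites with the available particles in that order. For ordered families of configurations, this has the same law as before.

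Write $\zeta(x)$ for the number of particles in block $x$, and call blocks \emph{sites}. A ring on the bond $(x,x+1)$ has a direction and two thresholds $U,U'\in\{1,\ldots,m\}$. A right ring moves one particle to the right if $\zeta(x)\geq U$ and $\zeta(x+1)<U'$. A left ring moves one particle to the left if $\zeta(x)<U$ and $\zeta(x+1)\geq U'$. All types have positive rate. A sum over rings $A$ runs over bonds and types, weighted by the rates.

A \emph{$+$ path} is the trajectory of the discrepancy created by adding one particle to the process. A \emph{$-$ path} is defined in the same way by removing one. By the threshold rule, two paths of the same sign cannot cross, and they merge once they meet. A suitable finite sequence of rings packs the particles of a given interval to the right, or to the left. It also merges all paths of one sign in that interval.

The process is stationary with law $\nu_\rho$ and is defined for all real times. Inserting one extra ring either does nothing, or creates two opposite discrepancies at adjacent sites.

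\begin{lemma}\label{die}
These two discrepancies almost surely annihilate.
\end{lemma}
\begin{proof}
Take two paths of the same sign. Whenever they are within distance $k$, they merge in the next unit of time with probability at least $c_k>0$. So they either merge, or their distance tends to infinity along integer times. For paths started at consecutive available sites, the mean distance stays bounded, by translation invariance and the absence of crossings. By Fatou's lemma they merge. Hence all $+$ paths coalesce, and so do all $-$ paths.

Let $\Omega_\pm$ be the event that the position of the $+$ path, minus that of the $-$ path, tends to $\pm\infty$ along integer times. These events do not depend on the starting points. By ergodicity, each has probability $0$ or $1$.

Until they annihilate, the two discrepancies follow a $+$ path and a $-$ path of the original process. If they never annihilate, then their distance tends to infinity as above. So survival with positive probability implies that one of $\Omega_\pm$ has probability one.

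Now insert the ring at a uniform time in $[0,1]$. The resulting noise is absolutely continuous with respect to the original one. Seen from the new process, the same two discrepancies have their signs exchanged. So the other event also has probability one, which is impossible.
\end{proof}

Fix $0<s<s'$ and $|\lambda|\leq1$, and put
$$
N=h(0,s)-h(0,0),\qquad G=h(0,s')-h(0,s).
$$
Until the end of the proof of part (a), constants depend only on $q$ and $m$, unless stated otherwise.

Fix distinct $\tau,\tau'\in\{0,s,s'\}$, a time $u<\min(\tau,\tau')$ and a site $x$. Let $V$ be a configuration that is not full at any of $x,x+1,x+2$. Start three paths from these sites at time $u$. They are either the $+$ paths of $V$, or the $-$ paths of $V+\delta_x+\delta_{x+1}+\delta_{x+2}$. We say that they form a \emph{fork} if the origin separates the first two at time $\tau$, and the last two at time $\tau'$.

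Let $N(V)$ be the current through the origin during $(0,s]\cap(u,\infty)$, for the process started from $V$ at time $u$. For the two signs of paths, put
$$
\alpha^\pm(V)=\E\big[e^{\lambda N(V)};\ \text{fork}\big].
$$
The next lemma uses the Hecke structure. It replaces the estimates that would otherwise come from an explicit stationary measure.

\begin{lemma}\label{harnack}
If two such configurations $V,V'$ differ by at most one particle, at any location, then $\alpha^\sigma(V)\leq C\alpha^{\sigma'}(V')$ for all signs $\sigma,\sigma'$.
\end{lemma}
\begin{proof}
Work on the fine lattice. Consider two or three paths, which we call \emph{arms}. They remain distinct exactly as long as no symmetrizer acts on two of them. Until then, they are the second class particles between $V$ and $V+\text{arms}$, whichever sign is used.

Let $V'=V+\delta_d$, and condition on the evolution of the pair $(V,\ V'+\text{arms})$. This pair has at most four second class particles. Number them from left to right. One of them is not an arm; call it \emph{odd}. For the base $V$, the odd particle has a smaller color than the arms. For the base $V'$, it has a larger color.

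If a symmetrizer acts on three of these particles, then two arms merge in both cases. Otherwise, list the pairs $(i,i+1)$ on which symmetrizers act, omitting immediate repetitions, and call the resulting indices $i_1,\ldots,i_L$. At each step, the larger color goes to the right with probability $1/(1+q)$, independently of the other steps.

The arms remain distinct only if the odd particle belongs to every listed pair. This forces $|i_{k+1}-i_k|=1$, and it determines the outcome of every step except the last. The product of the forced probabilities is
$$
(1+q)^{-(L-1)}q^{\#\{k:\,i_{k+1}>i_k\}}\ \text{ for }V,\qquad
(1+q)^{-(L-1)}q^{\#\{k:\,i_{k+1}<i_k\}}\ \text{ for }V'.
$$
The ratio is $q^{i_L-i_1}$, and $|i_L-i_1|\leq2$. The last step contributes another factor $q^{\pm1}$. So the conditional probabilities that the arms remain distinct up to a given time, and are then at given positions, agree within a factor $q^{-3}$. The currents of $V$ and $V'$ differ by at most one.

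A fork requires three distinct arms up to time $\min(\tau,\tau')$, and two of them afterwards. Apply the comparison with two arms to the second period. Then apply it with three arms to the first period, using the Markov property. Changing the sign of the paths only changes the base for the second period by one particle, namely the discarded arm.
\end{proof}

The next lemma counts forks by local surgery and planarity, an idea that goes back to \cite{BK,LN}.

\begin{lemma}\label{count}
For each $(x,u)$, let $V_{x,u}$ be a configuration as above which depends only on $\zeta_u$ and equals $\zeta_u$ outside $\{x,x+1,x+2\}$. Then for either sign,
$$
\int du\sum_x\E\big[e^{\lambda N};\ \text{fork for }V_{x,u}\big]\leq C\,\E e^{\lambda N}.
$$
\end{lemma}
\begin{proof}
Let $I=\{x,\ldots,x+5\}$. Let $\Gamma_{x,u}$ be the event that the rings touching $I$ during $(u-1,u]$ are exactly a prescribed sequence of rings inside $I$. We choose this sequence to pack $I$ to the right if $\zeta_{u-1}$ has at most $3m$ particles in $I$, and to the left otherwise. Given the past at time $u-1$ and all other rings, this event has probability at least $p>0$.

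On $\Gamma_{x,u}$, the configuration at time $u$ is a function $\tilde\zeta$ of $\zeta_{u-1}$ and the other rings. In the first case $\tilde\zeta$ is empty at $x,x+1,x+2$, and in the second case it is full there. Let $F_{x,u}$ be the event that $\Gamma_{x,u}$ occurs and that the $+$ paths (first case) or the $-$ paths (second case) of the actual process from these sites form a fork.

Let $K$ be the number of rings touching $I$ during $(u-1,u]$. It is a Poisson variable independent of $\tilde\zeta$. The configurations $V_{x,u}$ and $\tilde\zeta$ differ by at most $C(1+K)$ particles, and the same bound holds for the currents up to time $u$. Apply Lemma \ref{harnack} repeatedly, first removing particles and then adding them. Since $\E\,C^{1+K}<\infty$ for every $C$, we get
$$
\E\big[e^{\lambda N};\ \text{fork for }V_{x,u}\big]\leq C'p^{-1}\,\E\big[e^{\lambda N};F_{x,u}\big].
$$

Call a path \emph{middle} if it is to the right of the origin at time $\tau$, and to the left at time $\tau'$. The second arm of a fork is middle. Suppose that $F_{x,u}$ occurs, and consider any path of the same sign at time $u-1$. If it is to the left of $I$, it stays weakly to the left of the first arm. Otherwise, at time $u$ it is weakly to the right of $x+2$, because of the packing. So it stays weakly to the right of the third arm. In neither case is it middle.

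Hence no fork of that sign starts from the actual process at a time $\leq u-1$. At a single time, the absence of crossings allows at most two values of $x$. Therefore $\int du\sum_x\mathbf 1_{F_{x,u}}\leq C$ for every realization.
\end{proof}

Let $\mathcal J(\zeta)$ be the rate of right jumps minus the rate of left jumps across the origin.

\begin{prop}\label{identity}
$\big|\E\big[e^{\lambda N}\big(\mathcal J(\zeta_{s'})-\mathcal J(\zeta_s)\big)\big]\big|\leq C|\lambda|\,\E e^{\lambda N}$.
\end{prop}
\begin{proof}
Let $Y=(N,G)$. Write $Y^{A,u}$ for its value when the ring $A$ is inserted at time $u$. Each coordinate changes by at most $2$. Define
$$
\theta(Y,Y')=\tfrac12\big(e^{\lambda N}+e^{\lambda N'}\big)(G'-G),\qquad\Psi(u)=\sum_A\E\,\theta(Y,Y^{A,u}).
$$
The function $\theta$ is antisymmetric. The sum converges by finite speed of propagation. We follow $\Psi$ from $u=-\infty$ to $u>s'$, where it vanishes.

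\emph{The remote past.} By translation invariance, we may insert the ring at a fixed bond at time $-T$, and sum over the bond at which $N$ and $G$ are measured. Only bonds crossed by a discrepancy during $(s,s']$ contribute. By finite speed of propagation and Cauchy--Schwarz,
$$
|\Psi(-T)|\leq C(s')\,\PP(\text{the two discrepancies are alive at time }0).
$$
This tends to zero by Lemma \ref{die}.

\emph{The jumps.} At $u=0,s,s'$, only rings at the origin cause a jump of $\Psi$. Moving such a ring across one of these times changes whether its particle is counted in $N$, in $G$, or in neither. This gives
\begin{align*}
\Psi(s'-)-\Psi(s'+)&=\E[e^{\lambda N}\mathcal J(\zeta_{s'})],\\
\Psi(s-)-\Psi(s+)&=-\E[e^{\lambda N}\mathcal J(\zeta_s)]+O(\lambda)\,\E e^{\lambda N},\\
\Psi(0-)-\Psi(0+)&=O(\lambda)\,\E e^{\lambda N}.
\end{align*}

\emph{The derivative.} At other times, $Y^{A,u}$ changes only when $u$ passes a ring $B$ of the noise. Write $Y^{BA}$ for the value of $Y$ when $B$ and then $A$ are inserted at time $u$. By Mecke's formula,
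$$
\Psi'(u)=\sum_{A,B}\E\big[\theta(Y^B,Y^{BA})-\theta(Y^B,Y^{AB})\big].
$$
Symmetrizing in $A$ and $B$ turns this into a sum around a closed loop:
\begin{equation}\label{loop}
\Psi'(u)=\frac12\sum_{A,B}\E\big[\theta(Y^B,Y^{BA})+\theta(Y^{BA},Y^A)+\theta(Y^A,Y^{AB})+\theta(Y^{AB},Y^B)\big].
\end{equation}
The loop contributes zero when $A$ and $B$ commute on $\zeta_u$. Checking the threshold rule shows that it also contributes zero when they are on the same bond.

For adjacent bonds, two cases remain, up to exchanging $A$ and $B$. In the first, only $A$ acts on $\zeta_u$, and it enables $B$; then the two rings have the same direction. In the second, both act on $\zeta_u$, and $A$ disables $B$ but not conversely; then they have opposite directions. (If each disables the other, the loop contributes zero.)

In both cases the loop is a triangle. Its vertices arise from one configuration by adding one particle at $x$, $x+1$ or $x+2$, or else by removing one particle at $x$, $x+1$ or $x+2$. So the three values of $Y$ are determined by three paths of the same sign. Each value depends only on the side of the origin on which its path lies at those of the times $0,s,s'$ that exceed $u$.

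If two of the paths are on the same side at all these times, then two vertices have the same $Y$, and the triangle contributes zero. Otherwise the paths form a fork for some $\tau,\tau'$, since they do not cross. The contribution is then the signed area of a triangle in the plane with coordinates $(e^{\lambda N},G)$, which is $O(\lambda)e^{\lambda N}$.

Lemma \ref{count} now gives $\int|\Psi'(u)|\,du\leq C|\lambda|\,\E e^{\lambda N}$. Adding the three parts proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}(a)]
The current through the origin differs from $\int\mathcal J(\zeta_t)\,dt$ by a martingale with bounded jump rates. So by Theorem \ref{steady}, the time average of the bounded variable $\mathcal J(\zeta_t)$ converges to $f(\rho)$ in $L^2$. Averaging Proposition \ref{identity} over $s'$ gives
$$
\E[e^{\lambda N}\mathcal J(\zeta_s)]=\big(f(\rho)+O(\lambda)\big)\,\E e^{\lambda N}.
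$$
On the other hand,
$$
\frac{d}{ds}\E e^{\lambda N}=\lambda\,\E[e^{\lambda N}\mathcal J(\zeta_s)]+O(\lambda^2)\,\E e^{\lambda N}.
$$
Hence $\frac d{ds}\log\E e^{\lambda N}=\lambda f(\rho)+O(\lambda^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}(b)]
We return to the fine lattice. By symmetry we may take $\rho<1/2$. By strict concavity, $f$ is strictly increasing on $[0,1/2]$. Put
$$
B(y)=h(y,0)-h(0,0)+\rho y,\qquad\Gamma(z,t)=tg(-z/t)-\rho z-tf(\rho)\geq0 .
$$
Part (a) and Theorem \ref{steady}(a) give
\begin{equation}\label{stat}
\min_{|y-x|\leq Ct}\big[B(y)+\Gamma(y-x,t)\big]=B(x)+\Op(\sqrt t).
\end{equation}
Let $v>0$ be a supergradient of $f$ at $\rho$. Then $\Gamma(-vt,t)=0$, so
\begin{equation}\label{onesided}
B(y)\geq B(x)-\Op(\sqrt{x-y})\qquad\text{for }y<x .
\end{equation}
For $\rho<r<1/2$ we have $\Gamma(z,t)\geq t(f(r)-f(\rho))+(r-\rho)z$. So there is $\kappa>0$ such that $\Gamma(z,t)\geq\kappa t$ whenever $z\geq-\kappa t$.

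Fix a small $\delta>0$. By a union bound, the following holds with overwhelming probability. For every integer $t\geq n$, all instances of \eqref{stat} and \eqref{onesided} with positions at most $t^2$, and with times and distances $O(t)$, have error at most $t^{1/2+\delta}$. We work on this event.

Call $(x,t)$ \emph{good} if \eqref{stat} has a minimizer $y\leq x-\kappa t$. In that case, \eqref{onesided} gives
$$
B(x')\leq B(y)+t^{1/2+\delta}\leq B(x)+2t^{1/2+\delta}\qquad\text{for }x-\kappa t\leq x'\leq x.
$$
If $(x,t)$ is not good, then a minimizer satisfies $B(y)\leq B(x)-\kappa t/2$. By \eqref{onesided}, $x<y\leq x+Ct$. For an integer $K\geq\max(2,C/\kappa)$, the last display shows that $(y,Kt)$ is not good either.

So if $(0,t)$ is not good, iteration produces points $0<y_i=O(K^it)$ with $B(y_i)\leq-cK^it$. This is impossible, since $\nu_\rho$ has density $\rho$. Therefore $(0,\lceil n/\kappa\rceil)$ is good. Together with \eqref{onesided}, this gives $B(-n)\prec\sqrt n$. All constants are locally uniform in $\rho$.
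\end{proof}

\subsection{Proof of Theorem \ref{kpz}}
Let $T$ be the time horizon. We use the basic coupling again. Define
$$
\Lambda_r(y,s;x,t)=H(y,s;x,t)+r(x-y)-(t-s)f(r),\qquad U_r(s;x,t)=\min_y\Lambda_r(y,s;x,t).
$$
These depend only on the noise. Write $z=x-y-v(t-s)$ for the displacement from the characteristic. Then
\begin{equation}\label{tilt}
\Lambda_r-\Lambda_{r'}=(r-r')z+(t-s)\big[f(r')-f(r)-v(r'-r)\big].
\end{equation}

\begin{prop}\label{iterate}
Let $T^{-1/3}\leq\epsilon\leq T^{-1/4}$. Then $U_r(s;x,t)\prec\sqrt{T\epsilon}$ for $|r-\rho|\leq\epsilon$ and $0\leq s\leq t\leq T$.
\end{prop}
\begin{proof}
Fix $K\geq1$, and suppose that $U_r\prec W$ for $|r-\rho|\leq(K+1)\epsilon$. We show that
$$
U_r\prec\sqrt R\quad\text{for }|r-\rho|\leq K\epsilon,\qquad\text{where }R=W/\epsilon+T\epsilon .
$$
By Lemma \ref{shape} we may start with $W=\sqrt T$. Since $T\epsilon^3\geq1$, finitely many iterations bring $W$ below $T^\delta\sqrt{T\epsilon}$, for any given $\delta>0$. So this step proves the proposition.

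\emph{Localization.} Take $r'=r\pm\epsilon$ in \eqref{tilt}. The bracket is $O(\epsilon^2)$ by the Taylor expansion at $\rho$, and $\Lambda_{r'}\geq U_{r'}$. Hence
\begin{equation}\label{cone}
\Lambda_r\geq\epsilon|z|-\Op(\epsilon R).
\end{equation}

\emph{Comparison with the stationary process.} Let $h_r$ be stationary with law $\nu_r$, and put $Z(x,t)=h_r(x,t)+rx-tf(r)$. By Lemma \ref{HL},
$$
Z(x,t)=\min_y\big[Z(y,s)+\Lambda_r(y,s;x,t)\big]+\Op(1).
$$
By Theorem \ref{normal}(b), the increments of $Z$ over a spatial distance $\ell$ are $\Op(\sqrt\ell)$. Also $R\geq\epsilon^{-2}$. So \eqref{cone} shows that the minimizers here and in $U_r$ both have $z\prec R$. Therefore
\begin{equation}\label{ZU}
U_r(s;x,t)=Z(x,t)-Z(x-v(t-s),s)+\Op(\sqrt R).
\end{equation}
The difference on the right has mean $O(1)$, so $\E U_r\prec\sqrt R$. Fix $\delta>0$, and let $x'\in x+m\Z$ be at distance about $10T^\delta R$ from $x$. Subtracting two instances of \eqref{ZU} gives
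\begin{equation}\label{near}
U_r(s;x,t)-U_r(s;x',t)\prec T^\delta\sqrt R .
\end{equation}

\emph{Independence.} Cut $[s,t]$ at times $s_i$ into $k\leq T/R+1$ pieces of length at most $R$. Note that $k\leq2/\epsilon\leq2\sqrt R$. By Lemma \ref{HL}, up to an error $\Op(k)$, $U_r(s;x,t)$ is the minimum of $\sum_i\Lambda_r(y_{i-1},s_{i-1};y_i,s_i)$ over chains ending at $x$.

By the triangle inequality, the value of a chain is at least $U_r(s;y_i,s_i)+\Lambda_r(y_i,s_i;x,t)$ for each $i$. So by \eqref{cone}, a minimizing chain stays within $\Op(R)$ of the characteristic through $(x,t)$. With overwhelming probability, we may thus restrict to chains within distance $T^\delta R$ of this line. Each piece lasts at most $R$. By finite speed of propagation, we may then erase all rings at distance more than $2T^\delta R$ from the line.

So $U_r(s;x,t)$ and $U_r(s;x',t)$ are within $\Op(\sqrt R)$ of two independent, identically distributed variables. By \eqref{near} and the symmetrization inequality, each is within $\Op(T^\delta\sqrt R)$ of its median. Since $\E U_r\prec\sqrt R$ and $\delta$ is arbitrary, $U_r\prec\sqrt R$.
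\end{proof}

\begin{proof}[Proof of Theorem \ref{kpz}(a)]
Take $\epsilon=T^{-1/3}$. Proposition \ref{iterate} and \eqref{tilt} give
$$
U_\rho\prec T^{1/3},\qquad\Lambda_\rho\geq T^{-1/3}|z|-\Op(T^{1/3}).
$$
Let $B(y)=h(y,0)-h(0,0)+\rho y$. By Lemma \ref{HL},
\begin{equation}\label{final}
h(x,T)-h(0,0)+\rho x-Tf(\rho)=\min_y\big[B(y)+\Lambda_\rho(y,0;x,T)\big]+\Op(1).
\end{equation}
Take $x=vT$, so that $z=-y$. Since $B(y)\prec\sqrt{|y|}$, the minimizer is $\Op(T^{2/3})$ and the minimum is $\Op(T^{1/3})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kpz}(b)]
Let $\eta$ have a hole at the origin, and let $\eta^2=\eta+\delta_0$. Fix a small $\delta>0$. Form $\eta^1$ by removing from $\eta$ the first $\lceil T^\delta\rceil$ particles to the right of the origin. Normalize the heights of $\eta^1$ and $\eta^2$ to agree at $+\infty$, and put $x=vT+T^{2/3+\delta}$.

For both configurations, the minimizer in \eqref{final} is $T^{2/3+\delta}+\Op(T^{2/3+\delta/2})$. This lies to the right of all the initial discrepancies. So the two heights at $(x,T)$ differ by $\Op(1)$. This difference counts the discrepancies to the right of $x$.

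Our second class particle is the single zero in the word of Lemma \ref{labels}, which is initially $01\cdots1$. So it is among the leftmost $\Op(1)$ discrepancies. Hence it is at most $x$ with overwhelming probability. The other bound follows in the same way, by adding particles to the left of the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kpz}(c)]
The upper bound follows from (a). For the lower bound, fix a small $\delta>0$ and put $\epsilon=T^{-1/3+\delta/4}$. Choose $L\in m\Z$ with $L\sim T^{2/3-\delta}$, and let $x=vT$ and $x'=x+L$.

Apply \eqref{tilt} with $r=\rho\pm\epsilon$ and $r'=\rho$. Since $f''(\rho)<0$,
$$
\Lambda_{\rho\pm\epsilon}\geq U_\rho\pm\epsilon z+cT\epsilon^2 .
$$
Both $U_\rho$ and $U_{\rho\pm\epsilon}$ are $\Op(\sqrt{T\epsilon})$, which is smaller than $T\epsilon^2$ by a power of $T$. So with overwhelming probability, at both $x$ and $x'$, the minimizers of $\Lambda_{\rho\pm\epsilon}$ satisfy $\pm y\geq cT\epsilon/3$. The minimizers in \eqref{final} are $\Op(T^{2/3})$, so they lie in between.

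Let $u_r(x)=\min_y[H(y,0;x,T)-ry]$ and $S_\pm=u_{\rho\pm\epsilon}(x)-u_{\rho\pm\epsilon}(x')$. Comparing minimizers by means of \eqref{monge} gives
$$
S_--\Op(1)\leq h(x,T)-h(x',T)\leq S_++\Op(1).
$$
The variables $S_\pm$ depend only on the noise, and $\E S_\pm=(\rho\pm\epsilon)L$. So $h(x,T)-h(x',T)$ is within $O(\epsilon L)=o(\sqrt L)$ of $S_-$ in $L^1$.

On the other hand, $h(0,0)-h(L,0)$ is independent of the noise, and is a sum of $L/m$ nonconstant i.i.d.\ terms. Hence
$$
\E\Big|\big[h(x,T)-h(0,0)\big]-\big[h(x',T)-h(L,0)\big]\Big|\geq c\sqrt L .
$$
The two brackets have the same law. Their variance is therefore at least $cT^{2/3-\delta}$, and $\delta$ is arbitrary.
\end{proof}

\begin{thebibliography}{CGRS}
\bibitem[ACH]{ACH} A. Aggarwal, I. Corwin, M. Hegde. Scaling limit of the colored ASEP and stochastic six-vertex models, arXiv:2403.01341; KPZ fixed point convergence of the ASEP and stochastic six-vertex models, arXiv:2412.18117.
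\bibitem[Ale]{Ale} K. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997).
\bibitem[BGRS]{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada. Euler hydrodynamics of one-dimensional attractive particle systems. \emph{Ann. Probab.} 34 (2006).
\bibitem[BKS]{BKS} M. Bal\'azs, J. Komj\'athy, T. Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48 (2012).
\bibitem[BS]{BS} M. Bal\'azs, T. Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.} 171 (2010).
\bibitem[Buf]{Buf} A. Bufetov. Interacting particle systems and random walks on Hecke algebras. arXiv:2003.02730.
\bibitem[BK]{BK} R. Burton, M. Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.} 121 (1989).
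\bibitem[CGRS]{CGRS} G. Carinci, C. Giardin\`a, F. Redig, T. Sasamoto. A generalized asymmetric exclusion process with $U_q(\mathfrak{sl}_2)$ stochastic duality. \emph{Probab. Theory Related Fields} 166 (2016).
\bibitem[Cha]{Cha} S. Chatterjee. The universal relation between scaling exponents in first-passage percolation. \emph{Ann. of Math.} 177 (2013).
\bibitem[CST]{CST} I. Corwin, H. Shen, L.-C. Tsai. ASEP$(q,j)$ converges to the KPZ equation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54 (2018).
\bibitem[CP]{CP} N. Cramp\'e, L. Poulain d'Andecy. Fused braids and centralisers of tensor representations of $U_q(gl_N)$. arXiv preprint, 2020.
\bibitem[JRS]{JRS} C. Janjigian, F. Rassoul-Agha, T. Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.
\bibitem[Kua]{Kuan} J. Kuan. Two dualities: Markov and Schur--Weyl. arXiv preprint, June 2020.
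\bibitem[LN]{LN} C. Licea, C. Newman. Geodesics in two-dimensional first-passage percolation. \emph{Ann. Probab.} 24 (1996).
\bibitem[Lig]{Lig} T. Liggett. Coupling the simple exclusion process. \emph{Ann. Probab.} 4 (1976).
\bibitem[OAI]{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math, 2026.
\bibitem[Sch]{Sch} G. Sch\"utz. Duality relations for asymmetric exclusion processes. \emph{J. Stat. Phys.} 86 (1997).
\bibitem[Sep]{Sep} T. Sepp\"al\"ainen. Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. \emph{Ann. Probab.} 27 (1999).
\bibitem[TW]{TW} C. Tracy, H. Widom. Asymptotics in ASEP with step initial condition. \emph{Comm. Math. Phys.} 290 (2009).
\bibitem[WA]{WA} J. Wehr, M. Aizenman. Fluctuations of extensive functions of quenched random couplings. \emph{J. Stat. Phys.} 60 (1990).
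\end{thebibliography}

\end{document}
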